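# Exact exponents for Shellsort with near-geometric gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zang proved a polynomial worst-case lower bound for Shellsort when the gaps stay within bounded distance of a geometric progression with rational ratio. We extend this bound to every algebraic ratio, show that our exponent is best possible for each ratio, and show that no such bound holds for any transcendental ratio. We also prove polynomial lower bounds for uniformly random inputs, with matching upper bounds in the classical cases. The average cost is $\Theta(N^{5/4})$ for the gaps of Hibbard, Papernov–Stasevich and Knuth, and $\Theta(N^{7/6})$ for Sedgewick's gaps, as experiments had suggested.

## 1. Introduction

A *table* for length $N$ is a set of integer gaps in $[1,N)$ containing $1$. Shellsort takes the gaps $h$ in decreasing order and insertion-sorts each residue class of positions modulo $h$. Let $W(N)$ be the maximum number of exchanges over all permutations of length $N$, and let $A(N)$ be the mean. The tables in our theorems have $O(\log N)$ gaps, so the theorems also hold for comparisons.

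A family of tables is *near-geometric with ratio* $\rho>1$ if, for some fixed $q,\kappa>0$, every gap is within $\kappa$ of a number $q\rho^k$ with $k\in\mathbb Z$. A *$\rho$-sequence* is an integer sequence $1=h_0<h_1<\cdots$ with $h_k=q\rho^k+O(1)$. The table of an infinite sequence consists of all its terms below $N$.

### Previous results

**Worst case.** For near-geometric tables with rational ratio $a/b$ in lowest terms, Zang [Za, Theorem 3] proved
$$W(N)=\Omega\big(N^{1+\log(a/b)/\log(a^2/b)}\big).\tag{1}$$
The integer case goes back to Pratt [Pr]. For Tokuda's sequence $\lceil(9(9/4)^k-4)/5\rceil$ [To], the exponent is $1.2695\ldots$. Liu [Li] matched (1), up to logarithmic factors, for a specially designed sequence. Zhao and Ni [ZN] developed related Fourier bounds for arbitrary tables. Zang suggested that (1) might extend to irrational ratios.

**Average case.** Du and Wan [DW] and Yu [Yu] recently showed that some tables have average cost $O(N\log N)$. Their constructions do not cover the classical sequences:

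- Hibbard's $2^k-1$, Papernov and Stasevich's $2^k+1$, and Knuth's $(3^k-1)/2$ (see [Kn]);
- Sedgewick's $1,8,23,77,\ldots$, whose terms after $1$ are $4^{k+1}+3\cdot2^k+1$ [Se];
- Sedgewick's $1,5,19,41,109,\ldots$, which merges $9\cdot4^k-9\cdot2^k+1$ and $4^k-3\cdot2^k+1$ [Se].

Experiments of Knuth [Kn] and Weiss [We] led to the conjectured averages $\Theta(N^{5/4})$ for sequences of the first kind and $\Theta(N^{7/6})$ for Sedgewick's. To my knowledge, the best proved lower bound for these sequences was $\Omega(N\log N)$ [JLV, Vi]. The best upper bounds were the worst-case bounds $O(N^{3/2})$ and $O(N^{4/3})$ [Pr, Se].

### New results

Let $\rho>1$ be algebraic, with primitive minimal polynomial
$$P(x)=b\prod_{i=1}^d(x-\rho_i)\in\mathbb Z[x],\qquad b>0,\quad\rho_1=\rho.$$
Define $D,\mu,\beta,\gamma$ by
$$\rho^D=b\prod_i\max(\rho,|\rho_i|),\qquad \rho^\mu=b\prod_i\max(1,|\rho_i|),\qquad \beta=\frac1{D+1},\qquad \gamma=\frac{2-\mu}{2(d+\mu)}.$$
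For transcendental $\rho$, put $\beta=0$.

**Theorem 1.** Near-geometric tables with algebraic ratio $\rho$ have $W(N)=\Omega(N^{1+\beta})$. If $\mu<2$, they also have $A(N)=\Omega(N^{1+\gamma})$.

For $\rho=a/b$, the first bound is (1), and the second applies when $a>b^2$. For Pisot and Salem numbers, including integers, $\beta=1/(d+1)$ and $\gamma=\beta/2$.

A matching upper bound must account for common factors and exact recurrences. For a $\rho$-sequence and $N>h_1$, put
$$G(N)=\max\{h_l/h_k:\ k\le l,\ h_l<N,\ \gcd(h_k,h_{k+1},\ldots,h_l)>1\}.$$
Let $\tau$ be the shift, $(\tau h)_k=h_{k+1}$. For algebraic $\rho$, let $\ell(m)$ be the least $j\ge0$ with $(P(\tau)h)_{m+j}\ne0$. Call the sequence *nondegenerate* if $\ell(m)=o(m)$, or if $\rho$ is transcendental.

**Theorem 2.** For every real $\rho>1$, every nondegenerate $\rho$-sequence satisfies
$$W(N)=N^{1+o(1)}\max\{N^\beta,G(N)\},\qquad A(N)\le N^{1+o(1)}\max\{N^{\beta/2},G(N)\}.$$

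**Corollary 3.**

(a) Take any $\rho$-sequence and add independent fair bits to all sufficiently large terms. Almost surely $W(N)=N^{1+\beta+o(1)}$. If $\rho$ is a Pisot or Salem number, then also $A(N)=N^{1+\beta/2+o(1)}$.

(b) Tokuda's sequence is nondegenerate, so Theorem 2 applies to it with $\beta=0.2695\ldots$.

Thus $1+\beta$ is the optimal exponent in Zang's theorem for every real ratio, and it exceeds $1$ exactly when the ratio is algebraic.

**Theorem 4.**

(a) Suppose $h_k=\Theta(\rho^k)$ with $\rho>1$, and for some fixed $g$ we have $\gcd(h_k,\ldots,h_{k+g})=1$ for all $k$. Then $A(N)=O(N^{5/4})$. If it is also a $\rho$-sequence with integer $\rho$, then $A(N)=\Theta(N^{5/4})$. This covers the sequences of Hibbard, Papernov–Stasevich and Knuth.

(b) Both of Sedgewick's sequences have $A(N)=\Theta(N^{7/6})$.

Two limitations should be stated. First, I do not bound $G(N)$ for Tokuda's unperturbed sequence. Corollary 3(b) shows that its exponent $1.2695\ldots$ can be raised only if, for infinitely many $N$, a consecutive run of more than 26% of its table has a common factor. Second, for algebraic ratios with $\mu>1$, the average-case bounds do not match.

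**Sources of ideas.** Using a character that large gaps nearly preserve is Zang's idea. Counting small keys in residue classes is a standard approach [JK, Yu]. Lemma 11 adapts the classical Thue–Pisot pigeonhole argument.

**Notation.** We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. Constants in $O,\ll,\asymp$ may depend on the sequence and on other fixed parameters. Throughout, $N$ is large.

## 2. Preliminaries

For a permutation $\sigma$, let $\Delta(\sigma)=\sum_j|\sigma(j)-j|$. An array is *$g$-sorted* if $\sigma(j)<\sigma(j+g)$ whenever both positions exist. We use three standard facts.

**(F1)** An exchange at gap at most $H$ changes $\Delta$ by at most $2H$.

**(F2)** A pass with gap $h$ on $\sigma$ makes at most $\min\{N^2/h,\,4\Delta(\sigma)/h\}$ exchanges (compare [DW, Yu]).

Indeed, it makes one exchange for each inversion $i<j$ with $h\mid j-i$. An inversion satisfies $j-i<|\sigma(i)-i|+|\sigma(j)-j|$. Charge it to the endpoint with larger displacement. Position $i$ then receives at most $4|\sigma(i)-i|/h$ charges.

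**(F3)** A $g$-sorted array remains $g$-sorted after any pass [Kn, §5.2.1, Theorem K].

By (F1), and (F2) with $h=1$, an input with $I$ inversions that is $h$-sorted for every gap $h>H$ requires at least
$$I/(8H)\tag{2}$$
exchanges.

Generate a random input using independent uniform keys $U_1,\ldots,U_N\in[0,1]$. Fix an initial segment of the passes, and let $\sigma$ be the permutation of ranks after them. At that time, let $S_p$ be the set of positions holding keys at most $p$, and let $S^{(s)}$ be the set of positions holding the $s$ smallest keys. Put $M(S)=|S\,\triangle\,\{1,\ldots,|S|\}|$. Then
$$\Delta(\sigma)=\sum_{s=0}^NM(S^{(s)}),\qquad \mathbb E\Delta(\sigma)=(N+1)\int_0^1\mathbb EM(S_p)\,dp.\tag{3}$$
The first identity counts position $j$ exactly $|\sigma(j)-j|$ times. The second follows because the $N+1$ spacings of the keys have mean $1/(N+1)$ and are independent of the ranks.

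A pass commutes with thresholding, so $S_p$ is a function of the independent bits $x_i=\mathbf 1[U_i\le p]$. On these bits, a pass moves the ones to the left within each residue class.

**Lemma 5.**

(a) Changing one $x_i$ from $0$ to $1$ adds exactly one position to $S_p$. Consequently, if $w_j$ are Euclidean vectors of norm at most $w$ and $F=\sum_{j\in S_p}w_j$, then $\mathbb E|F-\mathbb EF|^2\le Nw^2/4$.

(b) The probability $\phi_j=\Pr(j\in S_p)$ is nonincreasing in $j\ge1$.

*Proof.* (a) If one bit array is obtained from another by adding a single one, this remains true after a pass. The Efron–Stein inequality [St] states that $\operatorname{Var}F\le\sum_i\mathbb E\operatorname{Var}(F\mid x_j,\ j\ne i)$. Applied coordinatewise, it gives the bound $Np(1-p)w^2$.

(b) Extend the input by $x_j=1$ for $j\le0$ and $x_j=0$ for $j>N$. Passes act on all doubly infinite bit arrays that are eventually $1$ on the left and eventually $0$ on the right. This action agrees with the finite one, commutes with translation, and preserves the coordinatewise order.

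The extended input has independent coordinates with nonincreasing means. Hence $(x_{j+1})_j$ is stochastically dominated by $(x_j)_j$. The same then holds for the outputs, so $\phi_{j+1}\le\phi_j$. ∎

## 3. Lower bounds

**Proposition 6.** Suppose $r=r(N)>0$ satisfies $r\to0$ and $rN\to\infty$, and $\|rh\|\le h/(7N)$ for every gap $h>H$. Then $W(N)\gg N^2/H$.

*Proof.* Give position $j$ the key $f(j)=j+N\cos(2\pi rj)$, breaking ties arbitrarily. For a gap $h>H$,
$$f(j+h)-f(j)\ge h-2\pi N\|rh\|>0.$$
A fraction $1/3+o(1)$ of the positions in the first half have cosine at least $1/2$, and hence key above $N/2$. A fraction $1/3+o(1)$ of those in the second half have cosine at most $-1/2$, and hence key at most $N/2$. This gives $\Omega(N^2)$ inversions, and (2) applies. ∎

The next result is an average-case counterpart of Zang's basic inequality.

**Proposition 7.** Let $\alpha>0$, $H\ge1$ and $\|r\|\ge288/\sqrt N$. If $\|rh\|\le\alpha$ for every gap $h>H$ of a table, then
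$$A(N)\ge\frac1{1152}\min\Big\{\frac N\alpha,\frac{N^{3/2}}H\Big\}.$$

*Proof.* We may assume $A(N)\le N/(12\pi\alpha)$. Stop after the passes with gaps above $H$, and let $y_i$ be the position of the key that started at $i$. Each exchange moves two keys, so
$$\mathbb E\sum_i\|r(y_i-i)\|\le2\alpha A(N).\tag{4}$$
Define
$$F_p=\sum_{j\in S_p}e(rj),\qquad Z_p=\sum_{i=1}^N(x_i-p)e(-ri).$$

Fix all keys other than $U_i$, and consider the run with $U_i=p$. Thresholding this run by "$<p$" and by "$\le p$" gives the bit inputs with $x_i=0$ and $x_i=1$. So the position added in Lemma 5(a) is $y_i$, and
$$\mathbb E[F_p(x_i-p)]=p(1-p)\,\mathbb E[e(ry_i)\mid U_i=p].$$
Multiply by $e(-ri)$, sum over $i$, and integrate over $p$:
$$\int_0^1\mathbb E[F_pZ_p]\,dp=\sum_i\mathbb E\big[U_i(1-U_i)\,e(r(y_i-i))\big].$$
By (4) and $\operatorname{Re}e(x)\ge1-2\pi\|x\|$, the real part is at least $N/6-\pi\alpha A(N)\ge N/12$.

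Since $\mathbb EZ_p=0$, we may replace $F_p$ on the left by $F_p^0=F_p-\mathbb EF_p$. Lemma 5(a) gives $\mathbb E|F_p^0|^2\le N/4$. Expanding the fourth moment gives $\mathbb E|Z_p|^4\le3N^2$. By Hölder's inequality,
$$\mathbb E|F_p^0Z_p|\le(\mathbb E|F_p^0|)^{1/2}(\mathbb E|F_p^0|^2)^{1/4}(\mathbb E|Z_p|^4)^{1/4}\le N^{3/4}(2\,\mathbb E|F_p|)^{1/2}.$$
Integrating and applying Cauchy–Schwarz, we obtain $\int_0^1\mathbb E|F_p|\,dp\ge\sqrt N/288$.

The sum of $e(rj)$ over an interval has modulus at most $1/(2\|r\|)$. Hence $|F_p|\le M(S_p)+\sqrt N/576$. By (3), $\mathbb E\Delta(\sigma)\ge N^{3/2}/576$. By (F1), the remaining passes make at least $N^{3/2}/(1152H)$ exchanges on average. ∎

### Proof of Theorem 1

Let $\mathcal O$ be the ring of integers of $\mathbb Q(\rho)$. Write $\lambda^{(i)}$ for the image of $\lambda\in\mathbb Q(\rho)$ under $\rho\mapsto\rho_i$. Factor $(\rho)=\mathfrak a\mathfrak b^{-1}$ with coprime integral ideals. By Gauss's lemma, $\mathfrak b$ has norm $b$. Moreover,
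$$\lambda,\lambda\rho,\ldots,\lambda\rho^t\in\mathcal O\iff\lambda\in\mathfrak b^t,\tag{5}$$
and every nonzero $\lambda\in\mathfrak b^t$ has $\prod_i|\lambda^{(i)}|\ge b^t$.

Take $\varepsilon_2,\ldots,\varepsilon_d>0$, equal on complex conjugate pairs. The lattice $\mathfrak b^t$ has covolume $\asymp b^t$. Minkowski's convex body theorem therefore gives a positive $\lambda\in\mathfrak b^t$ with
$$|\lambda^{(i)}|\le\varepsilon_i\quad(i\ge2),\qquad \lambda\asymp b^t\prod_{i\ge2}\varepsilon_i^{-1}.$$
Here the lower estimate for $\lambda$ comes from the norm bound, and the constants depend only on $\rho$.

Let $n$ be the largest integer with $q\rho^n\le N+\kappa$. Put
$$m=n-t,\qquad H=q\rho^m+\kappa,\qquad r=\lambda/(q\rho^m).$$
Every gap $h>H$ is within $\kappa$ of $q\rho^{m+j}$ for some $0\le j\le t$. The trace of $\lambda\rho^j$ is an integer by (5), so
$$\|rh\|\le\kappa r+\sum_{i\ge2}\varepsilon_i|\rho_i|^j.\tag{6}$$

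*Worst case.* Choose $t=\lfloor n/(D+1)\rfloor-t_0$ and $\varepsilon_i=\varepsilon\max(\rho,|\rho_i|)^{-t}$, where $\varepsilon$ and $t_0$ are constants. The sum in (6) is at most $d\varepsilon\rho^{j-t}$, and
$$r\asymp\varepsilon^{1-d}\rho^{(D-1)t-m}\asymp\varepsilon^{1-d}\rho^{-(D+1)t_0}\rho^{-t}.$$
Also $h/N\asymp\rho^{j-t}$. None of these implied constants depends on $\varepsilon$ or $t_0$. Taking $\varepsilon$ small and then $t_0$ large gives $\|rh\|\le h/(7N)$. Now $r\asymp N^{-\beta}$ and $H\asymp N^{1-\beta}$, so Proposition 6 gives $W(N)\gg N^{1+\beta}$.

*Average case.* If $\mu<2$, then $0<\gamma\le1/4$. Put $K=N^\gamma$ and choose $t$ with $\rho^t\asymp K\sqrt N$, so that $H\asymp\rho^m\asymp\sqrt N/K$. Take $\varepsilon_i=K^{-1}\max(1,|\rho_i|)^{-t}$. Then
$$r\asymp K^{d-1}\rho^{(\mu-1)t-m}\asymp K^{d+\mu-1}N^{(\mu-2)/2}=K^{-1}.$$
By (6), Proposition 7 applies with $\alpha=O(1/K)$. It gives $A(N)\gg NK$. ∎

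## 4. An upper bound for one pass

Suppose $h_k\asymp\rho^k$, and let $h_n$ be the largest gap below $N$. Let $T_k$ be the number of exchanges in the pass with gap $h_k$. For $K\ge1$, define
$$B_m(K)=\Big\{\sum_{k=m}^na_kh_k\bmod h_m:\ a_k\in\mathbb Z,\ \sum_k|a_k|h_k\le Kh_m\Big\}.$$

**Proposition 8.** For $1\le m\le n$,
$$\mathbb ET_{m-1}\ll N\Big(K+\sqrt{\frac N{h_m|B_m(K)|}}\Big).$$
If $B_m(K)$ contains every residue, then $T_{m-1}\ll NK$ on every input.

*Proof.* Write $h=h_m$ and $B=B_m(K)$, and stop just after the pass with gap $h$. Let $S$ be any of the sets $S^{(s)}$ or $S_p$. For $c\in\mathbb Z/h\mathbb Z$, let $Y(c)$ count the elements of $S$ congruent to $c$. Put $\bar Y=|S|/h$. Norms below use counting measure on $\mathbb Z/h\mathbb Z$.

Both $S$ and $\{1,\ldots,|S|\}$ meet each residue class in an initial segment. The class counts of the second set are within $1$ of $\bar Y$. Hence
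$$M(S)\le h+\|Y-\bar Y\|_1.$$

By (F3), the array is $h_k$-sorted for each $m\le k\le n$. Every positive element of $S-h_k$ therefore lies in $S$. The two sets have equal size, so $|S\,\triangle\,(S-h_k)|\le2h_k$, and thus
$$\|Y(\cdot+h_k)-Y\|_1\le2h_k.$$
By translation invariance and the triangle inequality, $\|Y(\cdot+a)-Y\|_1\le2Kh$ for all $a\in B$. With $V=|B|^{-1}\sum_{a\in B}Y(\cdot+a)$, we get
$$M(S)\le h+2Kh+\|V-\bar Y\|_1.\tag{7}$$
If $B$ contains every residue, the last term vanishes. Then (3) and (F2) give the second assertion, since $h_{m-1}\asymp h$.

For the first assertion, take $S=S_p$. By Lemma 5(b), for $1\le c<c'\le h$,
$$0\le\mathbb EY(c)-\mathbb EY(c')=\sum_{i\ge0}(\phi_{c+ih}-\phi_{c'+ih})\le\sum_{i\ge0}(\phi_{c+ih}-\phi_{c+(i+1)h})\le1.$$
Both $\mathbb EV(c)$ and $\mathbb E\bar Y$ are averages of values of $\mathbb EY$. It follows that $\|\mathbb E(V-\bar Y)\|_1\le h$.

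Next, $V-\bar Y=\sum_{j\in S_p}w_j$, where $w_j=|B|^{-1}\mathbf 1_{j-B}-h^{-1}$ and $\|w_j\|_2^2\le1/|B|$. Lemma 5(a) and Cauchy–Schwarz give
$$\mathbb E\|V-\bar Y\|_1\le h+\tfrac12\sqrt{Nh/|B|}.$$
Insert this in (7), and apply (3) and (F2). ∎

## 5. Proof of Theorem 4

By (F2), any bounded number of initial passes costs $O(N)$. We may therefore assume that the larger gaps used below belong to the table.

**(a)** Write $h=h_m$. The set $\{0,h_{m+1},\ldots,h_{m+g}\}$ generates $\mathbb Z/h\mathbb Z$, so its iterated sumsets grow strictly until they fill the group. For a suitable constant $C$ and every integer $J\ge1$, this gives
$$|B_m(CJ)|\ge\min(J,h).$$
Apply Proposition 8 with $J=h$ when $h\le N^{1/4}$, and with $J=\lfloor(N/h)^{1/3}\rfloor$ otherwise:
$$\mathbb ET_{m-1}\ll\begin{cases}Nh,&h\le N^{1/4},\\ N(N/h)^{1/3},&h>N^{1/4}.\end{cases}$$
Summing over $m$ gives two geometric series, each $O(N^{5/4})$. For integer $\rho$ we have $d=\mu=1$, so $\gamma=1/4$ and Theorem 1 gives the lower bound. In each of the three named sequences, consecutive terms are coprime.

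**(b)** Each gap $h=h_m>1$ has the form
$$f(k)=u4^k+3v2^k+1,\qquad(u,v)\in\{(4,1),(9,-3),(1,-1)\},$$
and $f(k+1),f(k+2)$ also belong to the sequence. We have $h\equiv u+1\not\equiv0\pmod3$, and
$$f(k+2)-6f(k+1)+8f(k)=3,\qquad f(k+1)-4f(k)=\pm3y,$$
where $y=|v2^{k+1}+1|\asymp\sqrt h$. Thus, for a suitable constant $C$,
$$B_m(CJ)\supseteq\{3(i+jy)\bmod h:\ 0\le i,j<J\}.$$
The right side has $J^2$ elements if $J\le\min(y,h/y)$. It contains every residue if $J\ge\max(y,h/y)$.

When $h\le N^{1/3}$, take $J\asymp\sqrt h$ in the second range. When $h>N^{1/3}$, we have $(N/h)^{1/4}<\sqrt h$, so we can take $J\asymp(N/h)^{1/4}$ in the first range. Proposition 8 gives
$$\mathbb ET_{m-1}\ll\begin{cases}N\sqrt h,&h\le N^{1/3},\\ N(N/h)^{1/4},&h>N^{1/3}.\end{cases}$$
The sum is $O(N^{7/6})$.

For the lower bound, choose $s$ with $2^s\asymp N^{1/6}$. Gaps $f(k)$ with $k\ge s$ are congruent to $1$ modulo $2^s$, and all other gaps are $O(4^s)$. Proposition 7 with $r=\alpha=2^{-s}$ and $H\asymp N^{1/3}$ gives $A(N)\gg N^{7/6}$. ∎

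## 6. Proof of Theorem 2

### The lower bound

Suppose $v>1$ divides $h_k,\ldots,h_l$, where $h_l<N$. Let $\chi(j)\in\{0,1\}$ be the parity of the least nonnegative residue of $j$ modulo $v$. Give position $j$ the key $j+h_l\chi(j)$, breaking ties arbitrarily.

This input is $h$-sorted whenever $v\mid h$ or $h>h_l$, and hence for every gap $h\ge h_k$. Among any three consecutive positions, $\chi$ takes both values. So if $h_l$ exceeds a suitable constant, there are $\Omega(Nh_l)$ inversions, and (2) gives $W(N)\gg Nh_l/h_k$. For bounded $h_l$, the same conclusion follows from the reversed input, which gives $W(N)\gg N$.

Thus $W(N)\gg NG(N)$. Together with Theorem 1, this proves the lower bound.

### Counting frequencies

Let $h_n$ be the largest gap below $N$. Choose an integer $g\ge0$ with $\rho^g\asymp G(N)$, large enough that $h_{m+g}/h_m>G(N)$ for all $m$. Then
$$\gcd(h_m,\ldots,h_{m+g})=1\qquad\text{whenever }m+g\le n.\tag{8}$$
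Fix a sufficiently small constant $\delta\in(0,1/4)$, depending only on the sequence. For $m\ge1$ and $g\le t\le n-m$, define
$$R=\{r\in\mathbb R/\mathbb Z:\ rh_m\in\mathbb Z,\ \ \|rh_{m+j}\|\le\delta\rho^{j-t}\text{ for }0\le j\le t\}.$$

**Lemma 9.** For some $K\ll\rho^t\log^2N$,
$$|B_m(K)|\ge\frac{h_m}{|R|+1/h_m}.$$
In particular, if $R=\{0\}$, then $B_m(K)$ contains every residue.

*Proof.* Write $h=h_m$ and $L_j=\lceil\rho^{t-j}/\delta\rceil$. Let $X=\sum_{j=0}^ta_jh_{m+j}$, where the $a_j$ are independent and uniform on $\{0,\ldots,L_j-1\}$. If $rh\in\mathbb Z$ and $r\notin R$, then for some $j$,
$$|\mathbb Ee(rX)|\le\frac1{2L_j\|rh_{m+j}\|}\le\frac12.$$
Let $\nu$ be the law modulo $h$ of a sum of $\lceil\log_2h\rceil$ independent copies of $X$. It is supported in $B_m(K)$ for some $K\ll\rho^t\log^2N$. Its Fourier coefficients outside $R$ have modulus at most $1/h$. By Cauchy–Schwarz and Parseval,
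$$\frac1{|B_m(K)|}\le\sum_c\nu(c)^2\le\frac{|R|+1/h}{h}.$$
If $|R|=1$, this gives $|B_m(K)|>h-1$. ∎

The next two lemmas share a construction. Let $r\notin\mathbb Z$ represent an element of $R$, or a difference of two elements. Write
$$rh_{m+j}=y_j+\xi_j,\qquad y_j\in\mathbb Z,\quad \xi_0=0,\quad|\xi_j|\le2\delta\rho^{j-t}\quad(0\le j\le t).$$
Suppose $Q\in\mathbb Z[x]$, $0\le\ell\le t-\deg Q$, and $v=(Q(\tau)h)_{m+\ell}\ne0$. Then $vr=u+\eta$, where $u=(Q(\tau)y)_\ell\in\mathbb Z$ and $\eta=(Q(\tau)\xi)_\ell$. Define the integers
$$z_j=vy_j-uh_{m+j}=\eta h_{m+j}-v\xi_j.\tag{9}$$
We claim that
$$\text{if }|v\xi_j|<1\text{ for all }j\le g,\quad\text{then }|z_0|=|\eta|h_m\ge1.\tag{10}$$
Otherwise $z_0=0$, so $\eta=0$. Then (9) forces $\xi_j=0$ for all $j\le g$. By (8), $r\in\mathbb Z$, a contradiction.

**Lemma 10.** Let $\rho$ be algebraic, $\ell=\ell(m)$, and $t\ge\ell+d$. Then
$$|R|\le1+O(\rho^{m+d\ell-Dt}).$$

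*Proof.* Use the construction with $Q=P$. The sequence $P(\tau)h$ is bounded, so $v=O(1)$ and $\eta=O(\delta\rho^{\ell-t})$, with constants independent of $\delta$. Since $\delta$ is small, (10) applies. By (9), the integers $(P(\tau)z)_j$ for $0\le j\le t-d$ are $O(\delta)$, so they vanish.

Put $P_i(x)=P(x)/(x-\rho_i)$, $s=t-d+1$, and $\theta=(P_1(\tau)z)_0\in\mathbb Q(\rho)$. The recurrence for $z$ gives
$$(P_i(\tau)z)_j=\theta^{(i)}\rho_i^j\qquad(0\le j\le s).\tag{11}$$
The coefficients of $P_1$ are integer polynomials in $\rho$ of degrees $0,\ldots,d-1$, so they are linearly independent over $\mathbb Q$. As $z_0\ne0$, we have $\theta\ne0$.

Fix a positive integer $c$ with $cP_1\in\mathcal O[x]$. By (11) and (5), $c\theta\in\mathfrak b^s$. Hence
$$\prod_i|\theta^{(i)}|\gg b^t.\tag{12}$$

By (9), $z_j=\eta q\rho^{m+j}+O(\rho^{\ell+j-t})$. For $i\ge2$, the operator $P_i(\tau)$ annihilates the main term. Using (11) at $j=0$ and at $j=s$, we get
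$$|\theta^{(i)}|\ll\rho^\ell\max(\rho,|\rho_i|)^{-t}\qquad(i\ge2).$$
Also $|\theta|\ll|\eta|\rho^m+1\ll|\eta|\rho^m$, by (10). Substituting in (12) gives
$$|\eta|\gg\rho^{(D-1)t-m-(d-1)\ell}.\tag{13}$$

The values of $\eta$ attached to the elements of $R$, with $\eta=0$ for $r=0$, lie in an interval of length $O(\rho^{\ell-t})$. The value attached to a difference is the difference of the values. So (13) bounds their pairwise separation from below, and the count follows. ∎

**Lemma 11.** Let $\rho$ be transcendental and fix $\varepsilon>0$. If $n$ is large and $t\ge g+\varepsilon n$, then $R=\{0\}$.

*Proof.* Put $s=\lfloor\varepsilon n/4\rfloor$ and $k=\lceil5/\varepsilon\rceil$. There are more than $\rho^{s(k+1)}$ integer polynomials of degree at most $k$ with coefficients in $[0,\rho^s]$. Their values at $\rho$ lie in an interval of length $O(\rho^s)$. Subtracting two of them gives a nonzero $Q\in\mathbb Z[x]$ of degree at most $k$, with coefficients of modulus at most $\rho^s$, such that
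$$|Q(\rho)|\ll\rho^{-sk}\le\rho^{-n}.$$
Consequently $(Q(\tau)h)_{m+j}=O(\rho^s)$ for $0\le j\le s$.

Suppose $R\ne\{0\}$. We first find integers $z_0,\ldots,z_{s+k}$ and a real $\lambda$ with
$$z_j=\lambda\rho^j+O(1),\qquad1\ll|\lambda|\ll\rho^m,\qquad(Q(\tau)z)_j=0\quad(0\le j\le s).\tag{14}$$
If $(Q(\tau)h)_{m+j}=0$ for all $0\le j\le s$, take $z_j=h_{m+j}$.

Otherwise use construction (9), with a nonzero element of $R$ and some $\ell\le s$. Here $v=O(\rho^s)$ and $\eta=O(\rho^{2s-t})$. Since $t\ge g+4s$, (10) applies. For $j\le s$, the integer $(Q(\tau)z)_j$ is $O(\rho^{3s-t})=o(1)$, so it vanishes. This gives (14) with $\lambda=\eta q\rho^m$.

Extend $z_0,\ldots,z_s$ to an infinite rational sequence satisfying $Q(\tau)z=0$. Consider the $(C+1)^{s-k+1}$ integer polynomials $F$ of degree at most $s-k$ with coefficients in $\{0,\ldots,C\}$. The integer vectors $((F(\tau)z)_j)_{0\le j<k}$ take at most $O(Cs\rho^n)^k$ values. For a large enough constant $C$, two of them coincide.

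We obtain a nonzero $Q^*\in\mathbb Z[x]$, with coefficients of modulus at most $C$, such that the first $k$ terms of $Q^*(\tau)z$ vanish. This sequence also satisfies the recurrence $Q$, so it vanishes identically.

Let $\Gamma\in\mathbb Z[x]$ be the primitive greatest common divisor of $Q$ and $Q^*$. By Bézout's identity in $\mathbb Q[x]$, $\Gamma(\tau)z=0$. The degree of $\Gamma$ is at most $k$. Since $\Gamma$ divides $Q^*$, its leading coefficient has modulus at most $C$ and its roots have modulus at most $C+1$.

Thus $\Gamma$ belongs to a fixed finite set of nonzero integer polynomials. As $\rho$ is transcendental, $|\Gamma(\rho)|\gg1$. But (14) gives
$$0=(\Gamma(\tau)z)_{s-k}=\lambda\rho^{s-k}\Gamma(\rho)+O(1),$$
which is impossible for large $n$. ∎

### The upper bounds

Fix $\varepsilon>0$. In the algebraic case, nondegeneracy gives $\max_{m\le n}\ell(m)=o(n)$. For any $t\ge0$, the passes with index at least $n-t$ cost $O(N\rho^t)$ in total, by (F2). It remains to bound $T_{m-1}$ for $1\le m\le n-t$.

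*Worst case.* Take $t=\max(g,\lceil\beta n\rceil)+\lceil\varepsilon n\rceil$. For algebraic $\rho$,
$$m+d\ell(m)-Dt\le n-(D+1)t+o(n)\le-\varepsilon n,$$
so $R=\{0\}$ by Lemma 10. For transcendental $\rho$, Lemma 11 gives the same conclusion. By Lemma 9 and Proposition 8, $T_{m-1}\ll N\rho^t\log^2N$ on every input. Therefore
$$W(N)\ll N^{1+\varepsilon}\max\{N^\beta,G(N)\}\log^3N.$$

*Average case.* For transcendental $\rho$, use $A(N)\le W(N)$. For algebraic $\rho$, take $t=\max(g,\lceil\beta n/2\rceil)+\lceil\varepsilon n\rceil$, and let $B=B_m(K)$ be as in Lemma 9.

If $R=\{0\}$, then $T_{m-1}\ll N\rho^t\log^2N$ as before. Otherwise $|R|\le2(|R|-1)$, and Lemmas 9 and 10 give $|B|\gg\rho^{Dt-d\ell(m)}$. Since $h_m\ge|B|$ and $(D+1)t\ge n/2+\varepsilon n$,
$$\sqrt{\frac N{h_m|B|}}\le\frac{\sqrt N}{|B|}\ll\rho^{n/2-Dt+d\ell(m)}\le\rho^t.$$
In both cases Proposition 8 gives $\mathbb ET_{m-1}\ll N\rho^t\log^2N$. Therefore
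$$A(N)\ll N^{1+\varepsilon}\max\{N^{\beta/2},G(N)\}\log^3N.$$
As $\varepsilon$ was arbitrary, Theorem 2 follows. ∎

## 7. Proof of Corollary 3

**(a)** Reveal the random bits in order, and let $k$ be large. The term $h_k$ has $O(k)$ prime factors. Each of them divides a given later term with conditional probability at most $1/2$. So
$$\Pr\big(\gcd(h_k,\ldots,h_{k+j})>1\big)=O(k2^{-j}).$$
For algebraic $\rho$, each successive term of $P(\tau)h$ involves a new bit with nonzero coefficient. Hence $\Pr(\ell(k)\ge j)\le2^{-j}$.

Take $j=\lceil3\log_2k\rceil$ and apply the Borel–Cantelli lemma. Almost surely the sequence is nondegenerate and $G(N)\le(\log N)^{O(1)}$. Theorems 1 and 2 give the claims.

**(b)** Here $q=9/5$ and $\rho=9/4$. If $j\le\ell(m)$, then $h_{m+j}=\rho^jh_m$, so
$$\rho^j|h_m-q\rho^m|=|h_{m+j}-q\rho^{m+j}|=O(1).$$
Thus $\|q\rho^m\|\ll\rho^{-j}$. Mahler [Ma] proved that for positive algebraic $q$, coprime integers $a>b\ge2$ and $\varepsilon>0$, the inequality $\|q(a/b)^m\|<e^{-\varepsilon m}$ holds for only finitely many $m$. It follows that $\ell(m)=o(m)$. ∎
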